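# The Yamabe constant of S²×ℝ² and the four-dimensional surgery constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Yamabe constant of $S^2\times\mathbb R^2$ is attained exactly by the ground states of the planar cubic Schrödinger equation, so that it equals $59.40\ldots$. This answers the question of Akutagawa, Florit and Petean when both factors are two-dimensional. We deduce that the Ammann–Dahl–Humbert surgery constant $\Lambda_{4,1}$ has the same value. In particular, $S^2\times S^2$ has larger Yamabe invariant than $\mathbb{CP}^2$.

## 1. Introduction

The Yamabe constant of a Riemannian 4-manifold $(X,g)$ with scalar curvature $s_g$ is
$$Y(X,g)=\inf_{0\ne u\in C_c^\infty(X)}\frac{\int (6|\nabla u|^2+s_gu^2)}{(\int u^4)^{1/2}}.$$
For closed $X$, the Yamabe invariant is $\sigma(X)=\sup_gY(X,g)$. It is at most $\sigma(S^4)=8\sqrt6\,\pi\approx61.56$.

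Let $\gamma$ be the sharp planar Gagliardo–Nirenberg constant,
$$\gamma=\inf_{0\ne f\in H^1(\mathbb R^2)}\frac{\int|\nabla f|^2\int f^2}{\int f^4},$$
and let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$. By Weinstein [W] and Kwong [Kw], $\|\nabla Q\|_2^2=\|Q\|_2^2=2\gamma$, and the optimizers are the functions $\alpha Q(\beta(y-y_0))$. Put
$$Y_*=\sqrt{192\pi\gamma}.$$
Numerically $Y_*\approx59.4048$ [AFP]. The bounds $58.4<Y_*<59.5$ are proved in Section 2.

### The problem and earlier results

Akutagawa, Florit and Petean [AFP] asked whether the Yamabe constant of $M^m\times\mathbb R^n$, for a positive Yamabe metric on $M$, is computed by functions of the Euclidean variable alone. For $S^2\times\mathbb R^2$ such functions give $Y_*$. The best previous results known to me are the following.

* Petean and Ruiz [PR1] proved $Y(S^2\times\mathbb R^2)\ge0.68\,\sigma(S^4)$. Ruiz and Vázquez Juárez [RV] improved the factor to about $0.78$. The conjectured factor is about $0.965$. Linear stability of the conjectured minimizer was checked numerically in [PR2].
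* Ammann, Dahl and Humbert [ADH1] defined a constant $\Lambda_{4,1}$ such that surgery on a circle in a closed 4-manifold $X$ produces $X'$ with $\sigma(X')\ge\min\{\sigma(X),\Lambda_{4,1}\}$. They deduced $\Lambda_{4,1}\ge38.9$ from [PR1] in [ADH3]. Inserting [RV] improves this, but not beyond the bound of [RV] itself.
* One had $\sigma(S^2\times S^2)>16\pi\approx50.27$ by [BWZ], and $\sigma(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)\ge\sigma(\mathbb{CP}^2)=12\sqrt2\,\pi\approx53.31$ by [Ko, L]. See the list of unknown cases in [V].

### New results

Throughout, $\omega=1.001$. The fact that $\omega>1$ serves to identify the minimizers.

**Theorem 1.** Let $\Sigma$ be a closed connected surface with Gauss curvature at least $1$ and area $|\Sigma|$. Every $u\in H^1(\Sigma\times\mathbb R^2)$ satisfies
$$\int|\nabla_yu|^2\cdot\int\Big(\frac3\omega|\nabla_\Sigma u|^2+u^2\Big)\ \ge\ \gamma\,|\Sigma|\int u^4, \tag{1}$$
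where $y$ is the Euclidean variable.

**Theorem 2.** For the round metrics of curvature $1$,
$$Y(S^2\times\mathbb R^2)=Y_*,\qquad Y(\mathbb{RP}^2\times\mathbb R^2)=Y_*/\sqrt2 .$$
In both cases the $H^1$ minimizers are exactly the functions $\alpha Q((y-y_0)/\sqrt3)$ with $\alpha\neq0$.

**Theorem 3.** $\Lambda_{4,1}=Y_*$.

**Corollary 4.**

1. If $X=\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, or $X=S^2\times N$ for a closed surface $N$, then $\sigma(X)\ge Y_*>\sigma(\mathbb{CP}^2)$.
2. Every finitely presented group is the fundamental group of a closed orientable 4-manifold with $\sigma\ge Y_*$.
3. Suppose $\Gamma$ has a presentation with $k$ generators and $l$ relators, and $b_1(\Gamma)=k-l$. Then $\Gamma$ is the fundamental group of a closed 4-manifold with $\sigma$ exactly $12\sqrt2\,\pi$. This applies to all finite cyclic groups and all knot groups.

We do not settle the question of [AFP] in higher dimensions, and we do not determine $\sigma(S^2\times S^2)$.

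### Method

Brock, Chiacchio and Mercaldo [BCM] prove a weighted isoperimetric inequality by introducing a new angle that matches a given cumulative weight with a model weight. They then compare integrands pointwise.

We apply this device to the polar angle of $S^2$. Our weight is the Dirichlet energy of $u$ on the planar fibre. In [BCM] the weight is explicit and the new angle has derivative at least $1$. No such bound is available here. Instead we use the new angle to build an exact derivative whose addition makes the integrand pointwise nonnegative. The same matching, in the radial variable, gives the planar inequalities that we need.

All numerical steps in the proofs can be checked by hand.

## 2. Planar inequalities

In this section $f\ge0$ is a nonzero, compactly supported Lipschitz function on $\mathbb R^2$. Write
$$I_p=\int f^p,\qquad T=\int|\nabla f|^2,\qquad t=T/\gamma .$$

The proof of the next lemma is a radial form of the transport argument of [CNV]. Inequality (3), and the case $w(s)=s$ of (2), are due to Del Pino and Dolbeault [DD].

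**Lemma 5.** Let $w$ be continuous on $[0,\infty)$ and positive on $(0,\infty)$, with $w(0)=0$. Let $W(s)=2\int_0^sw$. Then
$$\int W(f)\,w(f)^2\le\sqrt{\frac{2T}{3\pi}}\int w(f)^3. \tag{2}$$
Moreover,
$$I_6\le TI_4/\pi. \tag{3}$$

*Proof.* By Schwarz symmetrization we may assume that $f$ is a nonincreasing function of $a=\pi|y|^2$, positive exactly on $[0,a_*)$. Then $T=4\pi\int a f'(a)^2\,da$.

Let $\Psi\in C^1[0,\infty)$ satisfy $\Psi(0)=0$ and $\psi:=\Psi'>0$ on $(0,\infty)$. Put $Z=\int_0^{a_*}\psi(f)^2da$. For $k\in\{2,3\}$ define $v:[0,a_*)\to[0,\infty)$ by
$$\int_0^a\psi(f)^2=Z\int_0^{v(a)}k(1+s)^{-k-1}\,ds .$$
Let $\mathbb E$ denote the mean with respect to $Z^{-1}\psi(f)^2da$ on $[0,a_*)$. Then
$$\mathbb E v=\frac1{k-1},\qquad v'=\frac{\psi(f)^2(1+v)^{k+1}}{kZ}.$$
Use in turn Cauchy–Schwarz, Tonelli's theorem, and the AM–GM inequality $(\sqrt{av})'\ge\sqrt{v'}$. This gives
$$\sqrt{\frac{TZ}{4\pi(k-1)}}\ \ge\int\sqrt{av}\,\psi(f)|f'|\,da=\int\Psi(f)(\sqrt{av})'\,da\ \ge\int\Psi(f)\sqrt{v'}\,da .$$
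Hence
$$\mathbb E\Big[\frac{\Psi(f)}{\psi(f)}(1+v)^{(k+1)/2}\Big]\le\sqrt{\frac{kT}{4\pi(k-1)}}. \tag{4}$$

For (2), take $k=3$ and $\Psi=W^{3/2}/3$. Then $\psi^2=Ww^2$ and $\Psi/\psi=W/(3w)$. By Cauchy–Schwarz and (4),
$$\frac94=(\mathbb E[1+v])^2\le\mathbb E\Big[\frac Ww(1+v)^2\Big]\,\mathbb E\Big[\frac wW\Big]\le\frac94\sqrt{\frac{2T}{3\pi}}\;\frac{\int w(f)^3}{Z}.$$

For (3), take $k=2$ and $\Psi=s^4/4$. By Hölder's inequality and (4),
$$8=(\mathbb E[1+v])^3\le\big(\mathbb E[f(1+v)^{3/2}]\big)^2\,\mathbb E[f^{-2}]\le\frac{8T}{\pi}\,\frac{I_4}{I_6}.\qquad\square$$

The function $(1+|y|^2)^{-2}$ has $T=4\pi/5$, $I_2=\pi/3$ and $I_4=\pi/7$. Thus $\gamma\le28\pi/15$. Combining (2) for $w=s$ and for $w=s^{2/3}$ gives $\gamma\ge9\pi/5$. These two bounds give $58.4<Y_*<59.5$.

Set
$$c_2=\sqrt{56/45}=1.1155\ldots,\qquad c_1=\frac6{5c_2}=\frac{27}{28}c_2=1.0757\ldots$$
Then $\sqrt{2T/(3\pi)}\le c_2\sqrt t$. The definition of $\gamma$, the two cases of (2) just used, and (3) give
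$$I_4\le tI_2,\qquad I_4\le c_2\sqrt t\,I_3,\qquad c_1I_3\le\sqrt t\,I_2,\qquad I_6\le\tfrac{28}{15}\,tI_4. \tag{5}$$

We need to improve the last inequality for functions that are nearly optimal in the first.

**Lemma 6.** Let $G=tI_2/I_4\ge1$ and $\kappa=I_2I_6/I_4^2$. If $I_2I_4\le c_2^2I_3^2$, then
$$\kappa\le1.745+2.995\,(G-1).$$

*Proof.* Put $e=G-1$. By (5), $\kappa\le\frac{28}{15}(1+e)$. At $e=0.11$ this bound is $2.072$, while the claimed bound is $2.07445$ and has larger slope. So we may assume $0\le e\le0.11$.

The statement is invariant under $f\mapsto\alpha f(\beta\,\cdot)$. We may therefore assume $I_2=I_4=1$. Then $t=G$, $\kappa=I_6$ and $c_2I_3\ge1$.

Let $\theta=c_2\sqrt G$. Apply (2) to $f/\theta$ with $w(s)=s^{2/3}(1+s^2/3)$. The square root in (2) is then at most $1$, so $\int f^2P(f/\theta)\le0$, where
$$\begin{aligned}P(s)&=\Big(1+\frac{s^2}3\Big)^2\Big(\frac2{11}s^3-\frac13s^2+\frac65s-1\Big)\\&=\frac2{99}s^7-\frac1{27}s^6+\frac{14}{55}s^5-\frac13s^4+\frac{54}{55}s^3-s^2+\frac65s-1 .\end{aligned}$$
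For $s\ge0$, the first three terms sum to at least $(\frac{14}{55}-\frac{11}{648})s^5\ge\frac{19}{80}s^5$. Also,
$$0\le\Big(s-\frac12\Big)^2\Big(s-\frac32\Big)^2\,\frac{38s+13}{160}=\frac{19}{80}s^5-\frac{139}{160}s^4+\frac{157}{160}s^3-\frac{17}{64}s^2-\frac{141}{1280}s+\frac{117}{2560}.$$
Subtracting and comparing coefficients gives
$$P(s)\ge0.535\,s^4-0.735\,s^2+1.31\,s-1.046\qquad(s\ge0).$$
Therefore
$$0.535\,\kappa\le\theta^2\,(0.735-1.31\,\theta I_3+1.046\,\theta^2).$$
Here $\theta^2=\frac{56}{45}(1+e)$, and $\theta I_3\ge\sqrt{1+e}\ge1+0.485e$ in our range of $e$. It follows that
$$\kappa\le2.33\,(1+e)(0.727+0.667e)\le1.694+3.25e+1.56e^2 .$$
The right side is convex. It is below $1.745$ at $e=0$ and below $2.071$ at $e=0.11$, so it lies below the claimed affine bound on the whole interval. $\square$

## 3. Proof of Theorem 1

### Step 1. Symmetrization

By density, and after replacing $u$ by $|u|$, we may take $u\ge0$ Lipschitz with compact support. With the area measure of $\Sigma$ normalized to mass $1$, the factor $|\Sigma|$ disappears from (1).

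For each $y$, replace $u(\cdot,y)$ by its equimeasurable rearrangement on the unit sphere $S^2$, monotone in the height $x\in[-1,1]$. Both surfaces carry their normalized measures.

By the Lévy–Gromov inequality, this does not increase any $L^p$ norm of the surface gradient [BM]. Rearrangement is also a contraction in every $L^p$. Taking difference quotients in $y$, we see that it does not increase $\int|\nabla_yu|^2$. The case $p=\infty$ shows that the new function is Lipschitz.

So it suffices to treat $u=u(x,y)$ on $S^2\times\mathbb R^2$. The normalized measure is $dx/2$, and $|\nabla_{S^2}u|^2=(1-x^2)u_x^2$.

By adding an arbitrarily small nonnegative bump function of $y$, we may assume that no fibre $u(x,\cdot)$ vanishes identically. Then
$$E(x)=\int_{\mathbb R^2}|\nabla_yu(x,y)|^2\,dy$$
is bounded above. It is also bounded below by a positive constant, by the definition of $\gamma$ and the continuity of the fibre integrals of $u^2$ and $u^4$.

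Multiply $u$ by a constant so that $\frac12\int_{-1}^1E\,dx=\gamma$. Inequality (1) becomes
$$\int_{-1}^1L\,dx\ge0,\qquad L(x)=\int_{\mathbb R^2}\Big(\frac3\omega(1-x^2)u_x^2+u^2-u^4\Big)dy. \tag{6}$$

### Step 2. The matching angle

Define $\xi(x)$ by
$$\int_{-1}^xE=\gamma\int_{-1}^{\xi(x)}ds .$$
With $x=-\cos\vartheta$ and $\xi=-\cos\varphi$, this matches the weight $E\sin\vartheta\,d\vartheta$ with $\gamma\sin\varphi\,d\varphi$. The map $\xi$ is a bi-Lipschitz bijection of $[-1,1]$ fixing the endpoints.

For $|x|<1$ put
$$\varepsilon=\frac{1-\xi^2}{1-x^2},\qquad\delta=\frac{(\xi-x)^2}{1-x^2},\qquad f=\frac{u(x,\cdot)}{\sqrt\varepsilon}.$$
Since $\xi$ is bi-Lipschitz, $\varepsilon$ lies between two positive constants. From now on $I_p$ and $t$ refer to this $f$, and are functions of $x$. In particular $\xi'=\varepsilon t$ almost everywhere.

Direct computation gives
$$\frac{\varepsilon'}\varepsilon=\frac{2(x-\xi t)}{1-x^2},\qquad\frac{2x(\xi-x)}{1-x^2}=1-\varepsilon-\delta,\qquad\frac{2\xi(\xi-x)}{1-x^2}=1-\varepsilon+\delta .$$
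Consequently,
$$\begin{aligned}(\xi-x)\,\varepsilon'/\varepsilon&=(1-\varepsilon)(1-t)-\delta(1+t),\\(\xi-x)\,\delta'&=\delta\,\big(\varepsilon(2t-1)-1-\delta\big).\end{aligned} \tag{7}$$

### Step 3. An exact derivative

Define
$$\zeta(\delta)=\min\Big\{\frac{3\delta}{2+\delta},\,1\Big\},\qquad c(\delta)=c_1+(c_2-c_1)\zeta(\delta).$$
Thus $c(\delta)$ increases from $c_1$ to $c_2$ on $[0,1]$ and equals $c_2$ afterwards. Let
$$H=\max\Big\{c(\delta)I_3,\ \min\Big\{\frac{I_2+I_4}2,\ c_2I_3\Big\}\Big\},\qquad\Theta=(\xi-x)\,\varepsilon H .$$
The middle expression is the one adapted to the optimizer $Q$, but estimating its derivative brings in $I_6$. The multiples of $I_3$ take over where Lemma 6 would not suffice.

The function $\Theta$ is locally Lipschitz on $(-1,1)$. It tends to $0$ at both endpoints, since $\varepsilon H$ is bounded. So (6) follows once we prove
$$L+\Theta'\ge0\quad\text{almost everywhere.} \tag{8}$$

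Two locally Lipschitz functions have the same derivative almost everywhere on the set where they agree. We may therefore differentiate $H$ one branch at a time.

Each branch has the form $H=\int j(f,\delta)\,dy$. Since $f_x=u_x/\sqrt\varepsilon-\varepsilon'f/(2\varepsilon)$,
$$\frac{\Theta'}\varepsilon=(\varepsilon t-1)H+(\xi-x)\frac{\varepsilon'}{\varepsilon}\Big(H-\frac12\int fj_f\Big)+(\xi-x)\delta'\int j_\delta+\frac{\xi-x}{\sqrt\varepsilon}\int j_fu_x .$$
On the other hand,
$$\frac L\varepsilon=\frac{3(1-x^2)}{\omega\varepsilon}\int u_x^2+I_2-\varepsilon I_4 .$$
By completing the square, the two terms containing $u_x$ sum to at least $-\frac{\omega\delta}{12}\int j_f^2$. Now insert (7).

For $j=\frac12(f^2+f^4)$ we obtain $(L+\Theta')/\varepsilon\ge A$, where
$$A=\frac{I_2-2I_4+tI_4}2+\frac\varepsilon2(tI_2-I_4)+\delta\Big[\frac{1+t}2I_4-\frac\omega{12}(I_2+4I_4+4I_6)\Big]. \tag{9}$$

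For $j=cf^3$, with either $c=c(\delta)$ or $c\equiv c_2$, put
$$\eta=\delta\,\frac{dc}{d\delta},\qquad q=\frac34\omega c^2\le\frac{14}{15}\omega<1.$$
We obtain $(L+\Theta')/\varepsilon\ge B$, where
$$B=I_2-2cI_3+\frac{(1+\varepsilon+\delta)(1+t)}2\,cI_3-(\varepsilon+q\delta)I_4+\eta\big(\varepsilon(2t-1)-1-\delta\big)I_3. \tag{10}$$

### Step 4. The pointwise inequality

We show that the relevant expression is nonnegative in each of three exhaustive cases. In doing so we treat $\varepsilon,\delta\ge0$ as free parameters.

**Case 1: $c(\delta)I_3<\frac12(I_2+I_4)<c_2I_3$.** Here $H=\frac12(I_2+I_4)$. We have $\delta<1$ and $I_2I_4\le c_2^2I_3^2$, so Lemma 6 applies.

The $\varepsilon$-term of (9) is nonnegative by (5), and we discard it. The rest is affine in $\delta$, so it suffices to check $\delta=0$ and $\delta=1$.

At $\delta=0$ it is nonnegative because $I_2+tI_4\ge2\sqrt{tI_2I_4}\ge2I_4$.

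At $\delta=1$, put $z=I_2/I_4$ and multiply by $12z/I_4$. The result is
$$(6-\omega)z^2-(6+4\omega)z+12G-4\omega\kappa .$$
The first two terms sum to at least $-(3+2\omega)^2/(6-\omega)>-5.006$. So the expression is at least
$$6.994+12(G-1)-4.004\,\kappa .$$
This is positive, since Lemma 6 gives $4.004\,\kappa\le6.987+11.992\,(G-1)$.

**Case 2: $c_2I_3\le\frac12(I_2+I_4)$.** Here $H=c_2I_3$, so we use (10) with $c=c_2$ and $\eta=0$. It can be written as
$$B=(I_2+I_4-2c_2I_3)+(1+\varepsilon+\delta)\Big(\frac{1+t}2c_2I_3-I_4\Big)+(1-q)\delta I_4. \tag{11}$$
The first term is nonnegative by assumption, the second by (5), and the third because $q<1$.

**Case 3: $\frac12(I_2+I_4)\le c(\delta)I_3$.** Here $H=cI_3$ with $c=c(\delta)$.

We prove $B\ge0$ for $0\le\delta\le1$ and every $\eta\in[0,\delta c'(\delta)]$, using the left derivative at $\delta=1$. This also covers $\delta\ge1$. Indeed, there $c=c_2$ and $\eta=0$, and (11) is nondecreasing in $\delta$.

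Dilating $f$ multiplies all $I_p$ by the same factor and preserves $t$. So we may assume $I_3=1$. Put $r=\sqrt t$. By (5) and the assumption of this case,
$$I_4\le r\sqrt{I_2I_4}\le cr .$$
The coefficient of $\varepsilon$ in (10) is therefore at least
$$\Big(\frac c2-\eta\Big)-cr+\Big(\frac c2+2\eta\Big)r^2 .$$
Since $0\le\eta\le0.06<c/4$, we have $(c-2\eta)(c+4\eta)\ge c^2$. So this quadratic is nonnegative, and we discard the $\varepsilon$-term.

Let $\nu=\min\{rI_2,c\}$. By (5) and the bound $I_4\le cr$,
$$c_1\le\nu\le c,\qquad I_4\le\nu r,\qquad I_2\ge\nu/r\ge\nu(2-r).$$
With $D=c(1+\delta)-\nu(1+q\delta)\ge0$, we get
$$\begin{aligned}B+\eta(1+\delta)&\ge\nu(2-r)-2c+\tfrac12c(1+\delta)(1+r^2)-q\delta\nu r\\&=-2(c-\nu)+Dr+\tfrac12c(1+\delta)(r-1)^2\\&\ge D-2(c-\nu)-\frac{D^2}{2c(1+\delta)} .\end{aligned}$$
As $\nu$ increases in $[c_1,c]$, the quantity $D\ge0$ decreases, while $D-2(c-\nu)$ increases because $q\delta<1$. So the last line is smallest at $\nu=c_1$.

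Put $\rho=c-qc_1$. At $\nu=c_1$ we have $D=c-c_1+\rho\delta$, and hence
$$B\ge\rho\delta-\big[c-c_1+\delta(1+\delta)c'(\delta)\big]-\frac{(c-c_1+\rho\delta)^2}{2c(1+\delta)}. \tag{12}$$

We estimate the three terms of (12).

* The function $\rho=c-\frac34\omega c_1c^2$ is concave and decreasing for $c\in[c_1,c_2]$. Its endpoint values are $c_1(1-\frac{243}{280}\omega)=0.1412\ldots$ and $c_2(1-\frac9{10}\omega)=0.1105\ldots$. Thus
$$0.14-0.03\,\zeta\le\rho\le0.142 .$$
* Since $c_2-c_1=c_2/28<0.04$, the bracket satisfies
$$c-c_1+\delta(1+\delta)c'(\delta)=(c_2-c_1)\,\delta\,\frac{12+9\delta}{(2+\delta)^2}\le0.04\,\delta\Big(3-\frac\zeta2\Big).$$
* We have $c-c_1\le0.06\,\delta$, $2c\ge2.15$ and $\delta/(1+\delta)\le\frac12$. So the last fraction is at most $0.202^2\,\delta/4.3\le0.01\,\delta$.

Altogether,
$$B\ge\delta\,(0.14-0.03\zeta-0.12+0.02\zeta-0.01)=0.01\,\delta(1-\zeta)\ge0 .$$

This proves (8), and with it Theorem 1. $\square$

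## 4. Geometric consequences

### Proof of Theorem 2

Let $\Sigma$ be $S^2$ or $\mathbb{RP}^2$ with curvature $1$. The product has scalar curvature $2$. By AM–GM and (1),
$$6\int|\nabla_yu|^2+2\int\Big(\frac3\omega|\nabla_\Sigma u|^2+u^2\Big)\ge\sqrt{48\gamma|\Sigma|}\;\|u\|_4^2 .$$
Equivalently,
$$\int(6|\nabla u|^2+2u^2)\ge\sqrt{48\gamma|\Sigma|}\;\|u\|_4^2+6\Big(1-\frac1\omega\Big)\int|\nabla_\Sigma u|^2 .$$
Since $|\Sigma|$ is $4\pi$ or $2\pi$, this gives the two lower bounds.

The quotient of $u$ equals $\sqrt{48\gamma|\Sigma|}$ if and only if $u$ depends only on $y$, is a Gagliardo–Nirenberg optimizer, and satisfies $6\int|\nabla u|^2=2\int u^2$. These are exactly the functions $\alpha Q((y-y_0)/\sqrt3)$. $\square$

### Proof of Theorem 3

For $0\le\lambda\le1$, let $\mathbb H_\lambda$ be the complete simply connected surface of curvature $-\lambda$. Put $Y_\lambda=Y(S^2\times\mathbb H_\lambda)$. We use the following facts from [ADH3, §§2–3]. The first rests on [ADH2], and the second is part of the definition of $\Lambda_{4,1}$.

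1. $\Lambda_{4,1}\ge\inf_{\lambda\in[0,1]}Y_\lambda$.
2. $\Lambda_{4,1}\le\mu$ whenever the equation $-6\Delta u+s_gu=\mu u^3$ has a positive, bounded, square-integrable $C^2$ solution with $\|u\|_4\le1$ on one of these products.
3. $Y_\lambda$ can be computed using functions that are radial in $\mathbb H_\lambda$.
4. $Y_1=\sigma(S^4)$.

Parametrize the concentric circles in $\mathbb H_\lambda$ by the area $a$ that they enclose. This is the volume-matching identification used in [ADH3]. Such a circle has squared length $4\pi a+\lambda a^2$.

The Yamabe quotient of a radial function, viewed as a function on $S^2\times[0,\infty)$ with the product measure, is therefore
$$\frac{\int\big[6(4\pi a+\lambda a^2)u_a^2+6|\nabla_{S^2}u|^2+2(1-\lambda)u^2\big]}{(\int u^4)^{1/2}} .$$
This is affine in $\lambda$, and the class of test functions does not depend on $\lambda$. By fact 3, $Y_\lambda$ is concave in $\lambda$. Theorem 2 and fact 4 then give
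$$Y_\lambda\ge(1-\lambda)Y_*+\lambda\,\sigma(S^4)\ge Y_* .$$
So $\Lambda_{4,1}\ge Y_*$ by fact 1. Applying fact 2 to the positive minimizer of Theorem 2 with $\|u\|_4=1$ gives the reverse inequality. $\square$

### Proof of Corollary 4

By [ADH1, Corollary 1.4] and Theorem 3, a surgery of dimension $0$ or $1$ on a closed 4-manifold does not decrease $\min\{\sigma,Y_*\}$.

(1) The manifold $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ is obtained from $S^4$ by surgery on a circle with the twisted framing. For products, [AFP, Theorem 1.1] states that
$$Y(S^2\times N,\,g_{S^2}+rh)\to Y(S^2\times\mathbb R^2)\qquad\text{as }r\to\infty$$
for any metric $h$ on $N$. Finally, $Y_*>58.4>12\sqrt2\,\pi$.

(2) Take a presentation with $k$ generators and $l$ relators. Perform $k$ zero-dimensional surgeries on $S^4$ to obtain $\#_k(S^1\times S^3)$. Then perform surgery on $l$ disjoint circles representing the relators. The resulting manifold $X$ has the required fundamental group, and $\sigma(X)\ge Y_*$.

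(3) The manifold $X$ just constructed has $\chi(X)=2-2k+2l$. If $b_1(X)=k-l$, then $b_2(X)=0$.

Let $X'=\mathbb{CP}^2\#X$. It has fundamental group $\Gamma$ and is obtained from $\mathbb{CP}^2$ by the same surgeries. Hence $\sigma(X')\ge12\sqrt2\,\pi$.

For the upper bound we use a theorem of Gursky and LeBrun [GL]. On a closed oriented 4-manifold with nontrivial positive definite intersection form, any integral lift $\mathfrak c$ of $w_2$ with $\mathfrak c^2>b_2$ gives $\sigma\le4\pi\sqrt{2\mathfrak c^2}$.

On $X'$, let $\mathfrak c$ be three times the hyperplane class plus an integral lift of $w_2(X)$. Such a lift exists because $X$ is spin$^c$, and it is torsion because $b_2(X)=0$. Thus $\mathfrak c^2=9$, and $\sigma(X')\le12\sqrt2\,\pi$. $\square$

## References

[ADH1] B. Ammann, M. Dahl, E. Humbert, *Smooth Yamabe invariant and surgery*, J. Differential Geom. 94 (2013).

[ADH2] B. Ammann, M. Dahl, E. Humbert, *Square-integrability of solutions of the Yamabe equation*, Comm. Anal. Geom. 21 (2013).

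[ADH3] B. Ammann, M. Dahl, E. Humbert, *Low-dimensional surgery and the Yamabe invariant*, J. Math. Soc. Japan 67 (2015); arXiv:1204.1197.

[AFP] K. Akutagawa, L. Florit, J. Petean, *On Yamabe constants of Riemannian products*, Comm. Anal. Geom. 15 (2007); arXiv:math/0603486.

[BCM] F. Brock, F. Chiacchio, A. Mercaldo, *A weighted isoperimetric inequality in a wedge*, arXiv preprint (2012).

[BM] P. Bérard, D. Meyer, *Inégalités isopérimétriques et applications*, Ann. Sci. École Norm. Sup. 15 (1982).

[BWZ] C. Böhm, M. Wang, W. Ziller, *A variational approach for compact homogeneous Einstein manifolds*, Geom. Funct. Anal. 14 (2004).

[CNV] D. Cordero-Erausquin, B. Nazaret, C. Villani, *A mass-transportation approach to sharp Sobolev and Gagliardo–Nirenberg inequalities*, Adv. Math. 182 (2004).

[DD] M. Del Pino, J. Dolbeault, *Best constants for Gagliardo–Nirenberg inequalities and applications to nonlinear diffusions*, J. Math. Pures Appl. 81 (2002).

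[GL] M. Gursky, C. LeBrun, *Yamabe invariants and spin$^c$ structures*, Geom. Funct. Anal. 8 (1998).

[Ko] O. Kobayashi, *Scalar curvature of a metric with unit volume*, Math. Ann. 279 (1987).

[Kw] M. K. Kwong, *Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$*, Arch. Rational Mech. Anal. 105 (1989).

[L] C. LeBrun, *Yamabe constants and the perturbed Seiberg–Witten equations*, Comm. Anal. Geom. 5 (1997).

[PR1] J. Petean, J. M. Ruiz, *Isoperimetric profile comparisons and Yamabe constants*, Ann. Global Anal. Geom. 40 (2011); arXiv:1010.3642.

[PR2] J. Petean, J. M. Ruiz, *Stable solutions of the Yamabe equation on non-compact manifolds*, arXiv preprint (2015).

[RV] J. M. Ruiz, A. Vázquez Juárez, *Lower bounds for isoperimetric profiles and Yamabe constants*, arXiv:2306.06042.

[V] J. Viaclovsky, *Critical metrics for Riemannian curvature functionals*, arXiv:1405.6080.

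[W] M. Weinstein, *Nonlinear Schrödinger equations and sharp interpolation estimates*, Comm. Math. Phys. 87 (1983).
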